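# Riemannian Bieberbach estimates and the Fontenele–Xavier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fontenele and Xavier extended Bieberbach's inequality $|f''(0)|\le 4|f'(0)|$ to conformal embeddings of the disc in $\mathbb R^n$, with one geometric and one dynamical correction term. We extend their estimate to all orders, with sharp constants and all equality cases. For minimal discs in $\mathbb R^3$ we remove the dynamical term. We also prove the conjecture that motivated their work: an injective conformal harmonic immersion $\mathbb C\to\mathbb R^3$, not assumed complete or proper, parametrizes a plane or a helicoid. More generally, every injectively immersed parabolic minimal surface in $\mathbb R^3$ has locally finite area, and is proper if it is complete.

## 1. Introduction

Write $D_r=\{|z|<r\}$ and $D=D_1$. Tensors and the inner product $\langle\cdot,\cdot\rangle$ are extended complex-multilinearly. Norms are Hermitian.

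### Known results

Let $N$ be a Riemannian surface diffeomorphic to a disc. A *normalized conformal attractor* at $p\in N$ is a conformal vector field $X$ with $X(p)=0$ and $(\nabla X)_p=-I$, all of whose positive orbits tend to $p$. Suppose $N\subset\mathbb R^n$ has second fundamental form $\sigma$. Fontenele and Xavier [FX] proved that every injective conformal immersion $f:(D,0)\to(N,p)$ and every such $X$ satisfy
$$
\big\|f_{zz}(0)-\sigma(e,e)+(\nabla^2X)_p(e,e)\big\|\le 4\|e\|,\qquad e=f_z(0). \tag{1}
$$
I know of no later improvement of (1). Their paper leaves three problems.

1. Find the higher-order versions of (1), corresponding to de Branges' theorem [dB].
2. Control the dynamical term $\nabla^2X$ a priori. They show that it cannot simply be deleted, even for minimal surfaces.
3. Prove the conjecture that the image of a conformal harmonic embedding $\mathbb C\to\mathbb R^3$ is a plane or a helicoid.

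The results closest to the conjecture assume properness or completeness. Meeks and Rosenberg [MR1] proved that a properly embedded simply connected minimal surface in $\mathbb R^3$ is a plane or a helicoid. A complete embedded minimal surface is known to be proper if it has finite topology (Colding–Minicozzi [CM1]), positive injectivity radius (Meeks–Rosenberg [MR2]), or finite genus and at most two limit ends (Meeks–Pérez–Ros [MPR]). Half-space theorems for parabolic minimal surfaces are proved in [Ne, BJP].

### New results

We address all three problems. Let $f:(D,0)\to(N,p)$ be a conformal immersion, let $e=f_z(0)$, and let $\nabla_z$ be the covariant derivative along $f$. The vectors on the left below are multiples of $e$ (see §2), so we may define numbers $u_j,x_j$ by
$$
\nabla_z^{\,j-1}f_z(0)=j!\,u_j\,e,\qquad (\nabla^jX)_p(e,\dots,e)=j!\,x_j\,e .
$$
Put $c_1=1$ and $(k-1)c_k=\sum_{j<k}j\,c_j\,x_{k+1-j}$, and set
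$$
B_k=k!\Big(\sum_{j=1}^k c_j\sum_{\substack{i_1+\dots+i_j=k\\ i_1,\dots,i_j\ge1}}u_{i_1}\cdots u_{i_j}\Big)e .
$$
When $N\subset\mathbb R^n$, the vector $B_2=\nabla_zf_z+\nabla^2X(e,e)$ is the one in (1). The next is
$$
B_3=\nabla_z^2f_z+3\nabla^2X(e,\nabla_zf_z)+\tfrac12\nabla^3X(e,e,e)+\tfrac32\nabla^2X\big(e,\nabla^2X(e,e)\big).
$$

**Theorem A.** *If $f$ is injective, then for every normalized conformal attractor $X$ and every $k\ge2$,*
$$\|B_k\|\le k\,k!\,\|f_z(0)\|.$$
*Equality holds for one $k$, and then for all $k$, exactly when $f^*X$ is the field $\dot z=-z\frac{1-\omega z}{1+\omega z}$ with $|\omega|=1$. On every $(N,p)$, some pair $(f,X)$ attains equality.*

A connected Riemann surface is *parabolic* if every positive superharmonic function on it is constant. The plane $\mathbb C$ is parabolic.

**Theorem B.** *Let $M$ be a parabolic Riemann surface, of any topology, and let $f:M\to\mathbb R^3$ be an injective conformal minimal immersion.*

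1. *The preimage of every compact subset of $\mathbb R^3$ has finite area.*
2. *If the induced metric is complete, then $f$ is proper.*
3. *If $M=\mathbb C$, then $f$ is proper and $f(\mathbb C)$ is a plane or a helicoid.*

Part 3 is the Fontenele–Xavier conjecture, with "embedding" weakened to "injective immersion".

For a conformal minimal immersion $f:D\to\mathbb R^3$ with metric $\lambda^2|dz|^2$ and Gauss curvature $K$, put
$$
\kappa=\lambda\sqrt{-K}=\sqrt2\,\frac{\|\sigma(f_z,f_z)\|}{\|f_z\|},\qquad S(r)=\sup_{D_r}\kappa,\qquad \tau(r)=\int_{D_r}|K|\,dA .
$$

**Theorem C.** *There are an absolute constant $C$, and constants $C_\Lambda$ and $C_\ell$ depending only on their subscripts, such that every nonflat injective conformal minimal immersion $f:D\to\mathbb R^3$ satisfies the following, with $e=f_z(0)$.*

1. *We have*
$$\|f_{zz}(0)-\sigma(e,e)\|\le C\Big(1+S(1)^2+\log\frac{S(1)}{S(1/2)}\Big)\|e\|.$$
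2. *If $\tau(1)\le\Lambda$, then*
$$\|f_{zz}(0)\|\le\Big(C_\Lambda+C\log\frac{\tau(1)}{\tau(1/4)}\Big)\|e\|.$$
3. *If the Gauss map takes each value at most $\ell$ times, then*
$$\|f_{zz}(0)\|\le C_\ell\|f_z(0)\|.$$

Together with (1), part 1 bounds the dynamical term of every attractor by curvature alone. Part 3 is Bieberbach's inequality with no correction term. The constants come from compactness arguments and are not explicit. Section 5 shows that the logarithmic terms have the right order, and that the theorem fails in $\mathbb R^4$.

### Methods

Theorem A follows from de Branges' theorem once $X$ is linearized. The main work is in Theorems B and C.

For Theorem B we study the set where the area of $f$ blows up, following an idea of White [W]. We show that the surface misses this set, by a version of the familiar principle that limit leaves of minimal laminations are stable. Our version needs no curvature bounds. We then show that the square root of the distance to this set is superharmonic. For the distance between minimal surfaces, this inequality is due to Colding and Minicozzi [CM2], who used it to reprove the half-space theorem. We need it for a closed set with no regularity, and we prove it by a two-point argument related to Neel's coupling [Ne].

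Theorem C uses rescaling in the manner of Zalcman [Z].

## 2. Proof of Theorem A

Orient $N$ so that $f$ is holomorphic. In a holomorphic coordinate $\zeta$ centred at $p$, with metric $\lambda^2|d\zeta|^2$, we have
$$\nabla_{\partial_\zeta}\partial_\zeta=\Gamma\partial_\zeta,\qquad \nabla_{\partial_\zeta}\partial_{\bar\zeta}=0,\qquad \Gamma=2\partial_\zeta\log\lambda .$$
Also $X=x\partial_\zeta+\bar x\partial_{\bar\zeta}$, where $x$ is holomorphic, $x(0)=0$ and $x'(0)=-1$.

Fix $k$, and replace $\zeta$ by $\int_0^\zeta e^{h}$, where $h=2\sum_{j=1}^k\partial_\zeta^j\log\lambda(0)\,\zeta^j/j!$. In the new coordinate, $\partial_\zeta^j\Gamma(0)=0$ for $0\le j<k$. Multiplying $\zeta$ by a constant, we also arrange that $\partial_\zeta=e$ at $p$.

Put $u=\zeta\circ f$. For $j\ge1$ we have $\nabla_z^{j-1}f_z=U_j\partial_\zeta$ and $\nabla^jX(\partial_\zeta,\dots,\partial_\zeta)=T_j\partial_\zeta$, where
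$$
U_1=u',\quad U_{j+1}=\partial_zU_j+(\Gamma\circ u)u'U_j,\qquad T_0=x,\quad T_{j+1}=\partial_\zeta T_j+(1-j)\Gamma T_j .
$$
For $j\le k$, all terms of $U_j$ and $T_j$ that involve $\Gamma$ vanish at $0$. So $u_j$ and $x_j$ are the Taylor coefficients of $u$ and $x$.

Near $p$, the holomorphic function
$$w=\zeta\exp\Big(-\int_0^\zeta\Big(\frac1{x(t)}+\frac1t\Big)dt\Big)$$
solves $xw'=-w$. Comparing coefficients shows that its first $k$ Taylor coefficients are $c_1,\dots,c_k$.

Let $\eta_t$ be the flow of $X$. Then $w\circ\eta_t=e^{-t}w$ near $p$. The formula $w=e^t\,w\circ\eta_t$, for $t$ large, extends $w$ holomorphically to $N$. The extension is injective because each $\eta_t$ is.

Thus $F=w\circ f$ is univalent, with $F(0)=0$ and $F'(0)=1$. Composing the power series gives
$$B_k=F^{(k)}(0)\,e .$$
De Branges' theorem states that $|F^{(k)}(0)|\le k\,k!$, with equality exactly for the Koebe functions $F=z/(1-\omega z)^2$, $|\omega|=1$. Since $f^*X$ is the field $\dot z=-F/F'$, the estimate and its equality case follow.

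Finally, let $F$ be a Koebe function. If $N$ is conformally $\mathbb C$, take a biholomorphism $w:(N,p)\to(\mathbb C,0)$ and put $f=w^{-1}\circ F$. Otherwise take a biholomorphism $f:(D,0)\to(N,p)$ and put $w=F\circ f^{-1}$. In both cases $w(N)$ is starlike, so $\dot w=-w$ is a normalized conformal attractor, and equality holds. ∎

## 3. Proof of Theorem B

In this section, gradients, Laplacians and integrals on $M$ refer to the induced metric. Minimality gives
$$\Delta(\psi\circ f)=\operatorname{tr}_P\operatorname{Hess}\psi$$
for any $C^2$ function $\psi$ on $\mathbb R^3$, where $P$ is the tangent plane of $f$.

Parabolicity is equivalent to the vanishing of the capacity of compact sets [G]. So there are $\chi_j\in C_c^\infty(M)$, with $0\le\chi_j\le1$ and $\chi_j=1$ on any given compact set for large $j$, such that
$$\int_M|\nabla\chi_j|^2\to0. \tag{2}$$

If $f$ is flat, it injects into a plane and part 1 is clear. **In §§3.1–3.4 we assume that $f$ is not flat.** Define the closed set
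$$L=\{y\in\mathbb R^3:\ f^{-1}(O)\text{ has infinite area for every open set }O\ni y\}.$$
Part 1 says that $L=\emptyset$.

### 3.1. The surface does not accumulate on itself

**Lemma 1.** *For each $z_0\in M$, some neighbourhood of $f(z_0)$ has relatively compact preimage. In particular, $f(M)\cap L=\emptyset$.*

*Proof.* **Step 1: a strict subsolution.** Let $J=\Delta+|\sigma|^2$ be the Jacobi operator. Since $\sigma\not\equiv0$, (2) gives $\int(|\nabla\chi_j|^2-|\sigma|^2\chi_j^2)<0$ for large $j$. Hence there is a smooth connected domain $U\Subset M$, containing $z_0$, whose first Dirichlet eigenfunction $\phi_1>0$ satisfies $J\phi_1=\mu_1\phi_1$ with $\mu_1>0$. We have
$$J(\phi_1^2)=2|\nabla\phi_1|^2+(2\mu_1-|\sigma|^2)\phi_1^2,$$
and $\nabla\phi_1\ne0$ on $\partial U$ by Hopf's lemma. So for small $c>0$, the function $\phi=\phi_1+c\phi_1^2$ satisfies
$$\phi>0\text{ in }U,\qquad \phi=0\text{ on }\partial U,\qquad J\phi\ge\mu\text{ on }\overline U \tag{3}$$
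for some constant $\mu>0$.

**Step 2: an inequality on the other sheets.** Let $\mathbf n$ be the unit normal, and choose an open set $U'$ with $\overline U\subset U'\Subset M$. Since $f$ is injective, for small $\delta$ the map $(z,t)\mapsto f(z)+t\mathbf n(z)$ is a diffeomorphism from $U'\times(-2\delta,2\delta)$ onto an open subset of $\mathbb R^3$.

Let $\Omega\subset M$ be the open set of points $w$ such that $f(w)$ has coordinates $(z,t)$ with $z\in U$ and $0<|t|<\delta$. On $\Omega$ define the positive smooth functions
$$d=|t|,\qquad \beta=\phi(z),\qquad v=d/\beta .$$
Below, $C$ depends only on $f|_{U'}$, $\phi$ and $\delta$.

Let $\pm k$ be the principal curvatures at $z$. The Euclidean Laplacian of $|t|$ is
$$\frac{k}{1+kd}-\frac{k}{1-kd}\le-2k^2d=-|\sigma|^2(z)\,d .$$
The Euclidean Hessian of $|t|$ is bounded and annihilates $\mathbf n(z)$. The component of $\mathbf n(w)$ orthogonal to $\mathbf n(z)$ has length $|\nabla d|$. Subtracting the second derivative in the direction $\mathbf n(w)$, we get
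$$\Delta d\le-|\sigma|^2(z)\,d+C|\nabla d|^2. \tag{4}$$

Now regard $\phi(z)$ as a function on the tube. The trace of its Hessian over a plane $P$ is Lipschitz in $(t,P)$. It equals $(\Delta\phi)(z)$ when $t=0$ and $P=\mathbf n(z)^\perp$. Hence
$$|\Delta\beta-(\Delta\phi)(z)|\le C(d+|\nabla d|). \tag{5}$$
By (3), (4) and (5),
$$\operatorname{div}(\beta^2\nabla v)=\beta\Delta d-d\Delta\beta\le-\mu d+C\big(\beta|\nabla d|^2+d^2+d|\nabla d|\big).$$
Using $d=\beta v$, $\beta\le C$ and $|\nabla d|\le\beta|\nabla v|+Cv$, we obtain a constant $C_0$ such that
$$\operatorname{div}(\beta^2\nabla v)\le-\mu\beta v+C_0\beta v^2+C_0\beta^2|\nabla v|^2 .$$
Choose $\varepsilon>0$ with $\varepsilon\max\phi<\delta$ and $2C_0\varepsilon\le\min(\mu,1)$. On $E=\{w\in\Omega:v<\varepsilon\}$ we then have
$$\operatorname{div}(\beta^2\nabla v)\le-\frac\mu2\beta v+\frac{\beta^2|\nabla v|^2}{2v}. \tag{6}$$

**Step 3: $E$ is empty.** We first check that the closure of $E$ in $M$ lies in $\Omega$. Let $w_i\in E$ tend to $w$. Then $f(w)$ has coordinates $(z,t)$ with $z\in\overline U$ and $|t|\le\varepsilon\phi(z)$. If $t=0$, injectivity gives $w=z$. Then $w_i\in U'$ for large $i$, so $f(w_i)$ has $t=0$, a contradiction. Thus $t\ne0$, which forces $z\in U$ and $w\in\Omega$.

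Consequently the function $\gamma$, equal to $1/v-1/\varepsilon$ on $E$ and to $0$ elsewhere, is locally Lipschitz on $M$ and supported in $\Omega$. Multiply (6) by $\chi_j^2\gamma$, integrate by parts, and use $0\le\gamma\le1/v$. This gives
$$
\frac\mu2\int_E\chi_j^2\beta\Big(1-\frac v\varepsilon\Big)
\le\int_E\beta^2\Big(-\frac{\chi_j^2|\nabla v|^2}{2v^2}+2\chi_j|\nabla\chi_j|\frac{|\nabla v|}v\Big)
\le2(\max\phi)^2\int_M|\nabla\chi_j|^2 .
$$
By (2), the open set $E$ is empty. So the neighbourhood $\{z\in U,\ |t|<\varepsilon\phi(z)\}$ of $f(z_0)$ has preimage exactly $U$. ∎

### 3.2. A maximum principle for $L$

The next lemma is the analogue, for a single parabolic surface, of White's theorem [W] on area blow-up sets.

**Lemma 2.** *The set $L$ has the following property.*

**(P)** *If $\psi$ is smooth near $y_0\in L$ and $\psi|_L$ has a local maximum at $y_0$, then $\operatorname{tr}_P\operatorname{Hess}\psi(y_0)\le0$ for some plane $P$.*

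*Proof.* Suppose all these traces are positive. Subtract $|y-y_0|^4$ from $\psi$ and add a suitable constant. We may then assume, for some $r,c>0$, that:

- $\psi(y_0)>0$;
- $\operatorname{tr}_P\operatorname{Hess}\psi\ge c$ on the ball $\{|y-y_0|\le r\}$, for all $P$;
- the compact set $Z=\{r/2\le|y-y_0|\le r,\ \psi\ge0\}$ misses $L$.

Let $\eta$ be a smooth cutoff, supported in $\{|y-y_0|<r\}$ and equal to $1$ on $\{|y-y_0|\le r/2\}$. The function $u=(\eta\psi_+^3)\circ f$ is bounded and $C^2$.

On $f^{-1}(Z)$, which has finite area, $\Delta u$ is bounded. Where $|f-y_0|<r/2$ we have $\Delta u\ge3c\,\psi_+^2\circ f$. Elsewhere $\Delta u=0$. Since $y_0\in L$, it follows that
$$\int(\Delta u)_-<\infty,\qquad\int(\Delta u)_+=\infty .$$
As $u$ is bounded, $\int\chi_j^2e^u\Delta u\to+\infty$. But
$$\int\chi_j^2e^u\Delta u=-\int e^u\big(\chi_j^2|\nabla u|^2+2\chi_j\langle\nabla\chi_j,\nabla u\rangle\big)\le\int e^u|\nabla\chi_j|^2\to0,$$
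a contradiction. ∎

### 3.3. The square root of the distance

A vector $a\in\mathbb C^3$ is *isotropic* if $\langle a,a\rangle=0$. If a plane $P$ has orthonormal basis $e_1,e_2$, the isotropic vectors of $P\otimes\mathbb C$ are the multiples of $e_1\pm ie_2$.

**Lemma 3.** *Let $P_1,P_2\subset\mathbb R^3$ be planes through $0$, and let $\xi\in\mathbb R^3$ be a unit vector. There are nonzero isotropic vectors $a_j\in P_j\otimes\mathbb C$ such that $a=a_1-a_2$ satisfies $|\langle a,\xi\rangle|^2\ge\frac23|a|^2$.*

*Proof.* If $P_1=P_2$, take $a_1=a_2$. Otherwise choose orthonormal coordinates in which $P_1$ is spanned by $(1,0,0),(0,c,s)$ and $P_2$ by $(1,0,0),(0,c,-s)$, where $c,s>0$ and $c^2+s^2=1$. Put $\nu_1=(1,ic,is)$ and $\nu_2=(1,ic,-is)$.

The space $W=\operatorname{span}(\nu_1,\nu_2)$ has the Hermitian-orthogonal basis $(1,ic,0),(0,0,1)$. The space $W'=\operatorname{span}(\nu_1,\bar\nu_2)$ has the Hermitian-orthogonal basis $(1,0,is),(0,1,0)$. So the orthogonal projections $b,b'$ of $\xi$ onto $W,W'$ satisfy
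$$|b|^2=\frac{\xi_1^2+c^2\xi_2^2}{1+c^2}+\xi_3^2,\qquad |b'|^2=\frac{\xi_1^2+s^2\xi_3^2}{1+s^2}+\xi_2^2 .$$
Therefore
$$(1+c^2)|b|^2+(1+s^2)|b'|^2=2 .$$
The two weights add up to $3$. So one of $b,b'$, which we call $a$, has $|a|^2\ge\frac23$. Then $|\langle a,\xi\rangle|^2=|a|^4\ge\frac23|a|^2$.

By construction, $a=a_1-a_2$ with $a_j\in P_j\otimes\mathbb C$ isotropic. Neither $a_j$ vanishes, because an isotropic vector $a$ satisfies $|\langle a,\xi\rangle|^2\le\frac12|a|^2$. ∎

**Lemma 4.** *Let $L\subset\mathbb R^3$ be any nonempty closed set with property* (P), *and let $f:M\to\mathbb R^3\setminus L$ be any conformal minimal immersion. Then $u=\operatorname{dist}(f,L)^{1/2}$ is superharmonic.*

*Proof.* Suppose not. Since $u$ is continuous, there are a local holomorphic coordinate $z$ and a smooth function $\varphi\le u$ near $0$ with $\varphi(0)=u(0)$ and $\varphi_{z\bar z}(0)>0$. Subtracting a small multiple of $|z|^2$, we may assume that $\varphi\le u-\varepsilon|z|^2$ for some $\varepsilon>0$.

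Let $y_0\in L$ be a nearest point to $f(0)$, and put
$$G(z,y)=\varphi(z)-|f(z)-y|^{1/2}.$$
This function is smooth near $(0,y_0)$. It satisfies $G(0,y_0)=0$ and $G(z,y_0)\le-\varepsilon|z|^2$. So $G(\cdot,y_0)$ has a nondegenerate maximum at $0$. By the implicit function theorem, for a small fixed $r$ the function
$$\psi(y)=\max_{|z|\le r}G(z,y)$$
is smooth near $y_0$. Moreover $\psi(y_0)=0$ and $\psi\le0$ on $L$.

Let $P$ be any plane through $0$. Apply Lemma 3 with $P_1$ the tangent plane of $f$ at $0$, with $P_2=P$, and with $\xi$ the direction of $f(0)-y_0$. Conjugating both $a_j$ if necessary, we have $a_1=\alpha f_z(0)$ with $\alpha\ne0$. For $\zeta$ near $0$ put
$$y(\zeta)=y_0+a_2\zeta+\overline{a_2\zeta},\qquad F(\zeta)=f(\alpha\zeta)-y(\zeta).$$
The map $F$ is harmonic, and $F_\zeta(0)=a$. The Hessian of $|\cdot|^{1/2}$ at $F(0)$ is $\frac12|F(0)|^{-3/2}(I-\frac32\xi\otimes\xi)$. Hence
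$$\partial_\zeta\partial_{\bar\zeta}|F|^{1/2}(0)=\tfrac12|F(0)|^{-3/2}\big(|a|^2-\tfrac32|\langle a,\xi\rangle|^2\big)\le0 .$$
The function $\psi(y(\zeta))-\varphi(\alpha\zeta)+|F(\zeta)|^{1/2}$ is nonnegative and vanishes at $0$. Its Laplacian at $0$ is therefore nonnegative, which gives
$$\tfrac12|a_2|^2\operatorname{tr}_P\operatorname{Hess}\psi(y_0)\ge|\alpha|^2\varphi_{z\bar z}(0)>0 .$$
Since $P$ was arbitrary, this contradicts (P). ∎

### 3.4. Proof of part 1

Suppose $L\ne\emptyset$. By Lemmas 1, 2 and 4, $\operatorname{dist}(f,L)^{1/2}$ is positive and superharmonic. By parabolicity, $\operatorname{dist}(f,L)$ is a constant $c>0$.

Fix $z_0\in M$, let $y_0\in L$ be a nearest point to $f(z_0)$, and put $b=\frac12(y_0-f(z_0))$, so that $|b|=c/2$. Then $\operatorname{dist}(f+b,L)\ge c/2$, with equality at $z_0$. Applying Lemma 4 to $f+b$ gives $\operatorname{dist}(f+b,L)\equiv c/2$.

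For any $z\in M$, let $y\in L$ be a nearest point to $f(z)+b$. Then
$$c\le|y-f(z)|\le|y-f(z)-b|+|b|=c .$$
Equality in the triangle inequality forces $y=f(z)+2b$. The function $w\mapsto|f(w)-y|$ is at least $c$ everywhere and equals $c$ at $z$. So $b$ is normal to the surface at $z$.

This holds for every $z$, so $f$ is flat, a contradiction. Thus $L=\emptyset$. ∎

### 3.5. Proof of parts 2 and 3

We use the standard fact that a relatively compact intrinsic unit ball in a minimal surface has area at least $\pi$. To recall the proof, let $A(r)$ be the area of the intrinsic ball of radius $r$ about $w$. Integrating $\Delta|f-f(w)|^2=4$ gives $2A(r)\le rA'(r)$ for almost every $r$, so $A(r)/r^2$ is nondecreasing.

Suppose $f$ is not proper. Then there are $T$ and a divergent sequence $w_n\in M$ with $|f(w_n)|<T$. It suffices to find a subsequence whose intrinsic unit balls are relatively compact and pairwise disjoint. Then $\{|f|\le T+1\}$ has infinite area, contrary to part 1.

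If the metric is complete, such a subsequence exists by the Hopf–Rinow theorem. This proves part 2.

Now let $M=\mathbb C$, and put $\theta=\min(|f|,T+2)$. By part 1, $\theta$ has finite Dirichlet integral. Conformal invariance and the Cauchy–Schwarz inequality give
$$\int_1^\infty\Big(\operatorname*{osc}_{|z|=r}\theta\Big)^2\frac{dr}r\le2\pi\int|\nabla\theta|^2<\infty .$$
So there are radii $r_i\uparrow\infty$ such that $\theta$ has oscillation less than $1$ on $|z|=r_i$. By Liouville's theorem and the maximum principle, $\max_{|z|=r}|f|\to\infty$. Hence $|f|>T+1$ on $|z|=r_i$ for large $i$.

For large $n$, the intrinsic unit ball about $w_n$ therefore lies in one of the annuli $r_i<|z|<r_{i+1}$. Passing to a subsequence, these annuli are distinct, as required.

Thus $f$ is proper, and $f(\mathbb C)$ is a properly embedded simply connected minimal surface. By [MR1], it is a plane or a helicoid. ∎

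## 4. Proof of Theorem C

In this section, gradients, Laplacians and integrals are Euclidean. Let $q=\langle f_{zz},\mathbf n\rangle$, which is holomorphic, and let $g$ be the meromorphic Gauss map. We use the standard identities
$$
f_{zz}=2(\log\lambda)_zf_z+q\,\mathbf n,\qquad \Delta\log\lambda=\kappa^2,\qquad \kappa=\frac{2|q|}\lambda=\frac{2|g'|}{1+|g|^2}. \tag{7}
$$
In particular, $\|f_{zz}-\sigma(f_z,f_z)\|=|\nabla\log\lambda|\,\|f_z\|$.

### 4.1. Proof of part 1

We may assume $S(1)<\infty$. Put $m=1+S(1)^2+\log\big(S(1)/S(1/2)\big)$. We must show that $|\nabla\log\lambda(0)|\le Cm$.

**Step 1: decomposition.** Let $V$ be the logarithmic potential of $\kappa^2$ on $D$. Then $\Delta V=\kappa^2$ and $|V|+|\nabla V|\le CS(1)^2$. Write
$$\log\lambda=V+\operatorname{Re}h,\qquad Q=2qe^{-h},\qquad\text{so that}\quad|Q|=\kappa e^V, \tag{8}$$
with $h$ and $Q$ holomorphic. It suffices to prove $|h'(0)|\le Cm$.

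We claim that every disc $B\subset D_{1/2}$ of radius $r$ satisfies
$$\int_B|Q'/Q|\le Cmr. \tag{9}$$
By (8), there is $z_*\in\overline D_{1/2}$ with $|Q(z_*)|\ge e^{-Cm}\sup_D|Q|$. Move $z_*$ to $0$ by a disc automorphism and apply Jensen's formula. This shows that $Q$ has at most $Cm$ zeros $z_j$ in $D_{3/4}$.

Let $Q_1$ be the quotient of $Q$ by the Blaschke product of these zeros. Then $\log(\sup_D|Q|/|Q_1|)$ is nonnegative and harmonic on $D_{3/4}$, and at most $Cm$ at $z_*$. By Harnack's inequality, its gradient is at most $Cm$ on $D_{1/2}$. Hence
$$|Q'/Q|\le Cm+\sum_j|z-z_j|^{-1}\quad\text{on }D_{1/2},$$
and (9) follows.

**Step 2: rescaling.** Suppose there is a sequence $f_n$ with $|h_n'(0)|/m_n\to\infty$. Let $z_n$ maximize $(\frac12-|z|)|h_n'(z)|$ on $\overline D_{1/2}$, and put
$$A_n=h_n'(z_n),\qquad R_n=\tfrac12\big(\tfrac12-|z_n|\big)|A_n| .$$
Both $|A_n|/m_n$ and $R_n/m_n$ tend to infinity.

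Pass to the variable $\zeta=A_n(z-z_n)$, keeping the same names for the functions. The identities (8) persist after adding a constant to $h_n$ and multiplying $Q_n$ by a constant. The bound (9) is scale invariant. On $|\zeta|<R_n$ we have $|h_n'|\le2$ and $h_n'(0)=1$. So the Schwarz lemma and the bounds on $\kappa$ and $V$ give
$$|h_n'-1|\le3|\zeta|/R_n,\qquad \kappa_n+|\nabla V_n|\le Cm_n/|A_n|\to0 .$$

Put $r_n=(m_nR_n)^{1/2}$ and $t_n=(r_n/m_n)^{1/4}$. Then $t_n\to\infty$, $t_n/r_n\to0$ and $r_n/R_n\to0$. The disc $|\zeta|<r_n$ contains at least $c(r_n/t_n)^2$ disjoint discs of radius $t_n$, with $c>0$ absolute. By (9), on one of them
$$\int|Q_n'/Q_n|\le Cm_nt_n^2/r_n=C(m_n/r_n)^{1/2}\to0 .$$
Translate $\zeta$ so that this disc is centred at $0$.

Now $Q_n'/Q_n\to0$ in $L^1_{\rm loc}(\mathbb C)$. The distribution $\bar\partial(Q_n'/Q_n)$ is $\pi$ times the counting measure of the zeros of $Q_n$. So each compact set is eventually free of zeros, and $Q_n'/Q_n\to0$ locally uniformly. We conclude that, locally uniformly on $\mathbb C$,
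$$2(\log\lambda_n)_\zeta\to1,\qquad q_n/q_n(0)\to e^\zeta,\qquad\kappa_n\to0. \tag{10}$$

**Step 3: a self-intersection.** Apply a similarity of $\mathbb R^3$ so that $f_n(0)=0$, $\partial_\zeta f_n(0)=\frac12(1,-i,0)$ and $\mathbf n_n(0)=(0,0,1)$. Then $\lambda_n(0)=1$, so $q_n\to0$ locally uniformly. Pass to a subsequence with $q_n(0)/|q_n(0)|\to\omega$.

Since $\partial_\zeta f_n$ is holomorphic, the first identity in (7) is a linear differential equation along each ray from $0$. By (10), $\partial_\zeta f_n\to\frac12e^\zeta(1,-i,0)$. Hence $\mathbf n_n\to(0,0,1)$, and the horizontal projections $\Pi_n=f_n^1+if_n^2$ converge to $e^\zeta-1$ in $C^1_{\rm loc}$.

The function $b_n=\partial_\zeta f_n^3/q_n(0)$ satisfies
$$b_n'=2(\log\lambda_n)_\zeta\,b_n+\frac{q_n}{q_n(0)}\,\mathbf n_n^3,\qquad b_n(0)=0 .$$
So $b_n\to\zeta e^\zeta$, the solution of $b'=b+e^\zeta$ with $b(0)=0$. Integrating,
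$$\frac{f_n^3}{|q_n(0)|}\to 2\operatorname{Re}\Big(\omega\big((\zeta-1)e^\zeta+1\big)\Big).$$

Let $I$ be the segment from $0$ to $2\pi i$. By the inverse function theorem, for large $n$ there is a continuous map $s_n:I\to\mathbb C$ with $\Pi_n\circ s_n=\Pi_n$, and $s_n(\zeta)\to\zeta+2\pi i$ uniformly. Then, uniformly on $I$,
$$\frac{f_n^3(s_n(\zeta))-f_n^3(\zeta)}{|q_n(0)|}\to-4\pi\operatorname{Im}(\omega e^\zeta).$$
The limit takes both signs on $I$. So for large $n$ there is $\zeta\in I$ with $f_n(s_n(\zeta))=f_n(\zeta)$ and $s_n(\zeta)\ne\zeta$. This contradicts injectivity. ∎

### 4.2. A curvature estimate

**Lemma 5.** *If $f:D\to\mathbb R^3$ is an injective conformal minimal immersion with $\tau(1)\le\Lambda$, then $S(3/4)\le C_\Lambda$.*

*Proof.* Suppose not, and take a sequence with $S(3/4)\to\infty$. Rescale each domain about a maximum point of $(\frac78-|z|)\kappa$. This gives injective conformal minimal immersions $f_n:D_{R_n}\to\mathbb R^3$ of total curvature at most $\Lambda$, with
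$$R_n\to\infty,\qquad\kappa_n(0)=1,\qquad\kappa_n\le2 .$$
By Marty's theorem, a subsequence of the Gauss maps converges to a nonconstant meromorphic function $g$ on $\mathbb C$. It has finite spherical area, so it is rational.

The limit of $\kappa_n$ has isolated zeros. So part 1, applied on unit discs, bounds $|\nabla\log\lambda_n|$ locally uniformly. Normalize so that $f_n(0)=0$ and $\lambda_n(0)=1$. A subsequence then converges smoothly on compact sets to a conformal minimal immersion $f:\mathbb C\to\mathbb R^3$ with Gauss map $g$.

We claim that $f$ is injective. Suppose $f(z)=f(w)$ with $z\ne w$. The two sheets cannot be transverse, because a transverse intersection would persist for $f_n$. So they are graphs over a common tangent plane. As limits of disjoint graphs, they are weakly ordered. By the strong maximum principle, they coincide near the common point.

The restrictions of $f$ to small discs therefore give the set $\Sigma=f(\mathbb C)$ the structure of a conformal surface, possibly nonorientable. It is Hausdorff because it injects continuously into $\mathbb R^3$. The map $\pi:\mathbb C\to\Sigma$ induced by $f$ is a conformal local diffeomorphism. Its fibres are finite, because the points of a fibre have the same tangent plane and $g$ is rational and nonconstant.

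Lift $\pi$ to the universal cover $\widetilde\Sigma$, oriented so that the lift is holomorphic. The cover is not a sphere, since it carries nonconstant harmonic functions. It is not a disc, by Liouville's theorem. So $\widetilde\Sigma=\mathbb C$, and the lift is an entire function with finite fibres and no critical points. By Picard's theorem it is affine.

Thus $\pi$ is a finite covering. Its deck group is a finite group of similarities of $\mathbb C$ acting freely. Such a group fixes the centroid of an orbit, so it is trivial. This proves the claim.

By Theorem B, the nonflat surface $f(\mathbb C)$ is a helicoid. But a helicoid has infinite total curvature, a contradiction. ∎

### 4.3. Proof of parts 2 and 3

Assume $\tau(1)\le\Lambda$. By Lemma 5, the decomposition (8) on $D_{3/4}$ has $|V|\le C_\Lambda$. The mean value inequality for $|Q|^2$ then gives $S(1/2)^2\le C_\Lambda\tau(1)$. Also $S(1/4)^2\ge\tau(1/4)$. Applying part 1 to $f(z/2)$ gives
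$$|\nabla\log\lambda(0)|\le C_\Lambda+C\log\frac{\tau(1)}{\tau(1/4)} .$$
Since $\kappa(0)\le C_\Lambda$, part 2 follows from (7).

For part 3, we have $\tau(1)\le4\pi\ell$, so $S(3/4)\le C_\ell$. Rotate $\mathbb R^3$ so that $g(0)=0$. Then there is $\rho\in(0,\frac12)$, depending only on $\ell$, such that $|g|\le1$ on $D_\rho$. On this disc, $|g'|\le\kappa\le2|g'|$.

Cartwright's theorem [H, Chapter 2] states that a holomorphic function $\sum a_jz^j$ on $D$ that takes each value at most $\ell$ times is bounded on $D_r$ by $C_\ell(1-r)^{-2\ell}\max_{j\le\ell}|a_j|$. Apply it to $g(\rho z)$ with $r=3/4$. Together with Cauchy's estimates, this gives $S(\rho/2)\le C_\ell\,S(\rho/4)$.

Part 1, applied to $f(\rho z/2)$, now gives $|\nabla\log\lambda(0)|\le C_\ell$. Since also $\kappa(0)\le C_\ell$, part 3 follows from (7). ∎

## 5. Sharpness

**The curvature terms.** Let $\mathcal H(x+iy)=(\sinh x\cos y,\ \sinh x\sin y,\ y)$ be the helicoid, and let $f(z)=\mathcal H(a+Rz)$ with $a\ge0$ and $R>0$. Then
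$$|\nabla\log\lambda(0)|=R\tanh a,\qquad \kappa=\frac R{\cosh(a+Rx)} .$$

- As $a\to\infty$, we have $S(1)\to0$, $\tau(1)\to0$ and $|\nabla\log\lambda(0)|\to R$. Both logarithms in Theorem C remain $O(1+R)$. So they cannot be replaced by terms of lower order.
- The Gauss map takes each value at most $1+R/\pi$ times. So $C_\ell$ must grow at least linearly in $\ell$.
- For $a=0$, we have $\kappa(0)=R$ and $\tau(1)/\tau(1/4)\le16$. So the constant $C_\Lambda$ must depend on $\Lambda$.

**Injectivity.** The immersed minimal discs with Weierstrass data $g=z$ and $e^{Rz}dz$ have $\kappa$ independent of $R$, while $|\nabla\log\lambda(0)|=R$. So all three parts of Theorem C need injectivity. The universal cover of the catenoid shows the same for Theorem B.

**Codimension.** The holomorphic curves $z\mapsto(e^{Rz},ze^{Rz})$ are injective minimal discs in $\mathbb R^4$. Their Gauss maps, given by the slope $z+1/R$, are injective and converge as $R\to\infty$. However, $|\nabla\log\lambda(0)|\to\infty$. So Theorem C fails in higher codimension.

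## References

[BJP] G. P. Bessa, L. P. Jorge, L. Pessoa, *Stochastic half-space theorems for minimal surfaces and H-surfaces of $\mathbb R^3$*, arXiv:2104.01675.

[CM1] T. H. Colding, W. P. Minicozzi II, *The Calabi–Yau conjectures for embedded surfaces*, Ann. of Math. 167 (2008).

[CM2] T. H. Colding, W. P. Minicozzi II, *Distance between minimal surfaces and flows*, arXiv:2605.10589.

[dB] L. de Branges, *A proof of the Bieberbach conjecture*, Acta Math. 154 (1985).

[FX] F. Fontenele, F. Xavier, *A Riemannian Bieberbach estimate*, arXiv:0905.2604.

[G] A. Grigor'yan, *Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds*, Bull. Amer. Math. Soc. 36 (1999).

[H] W. K. Hayman, *Multivalent Functions*, 2nd ed., Cambridge University Press, 1994.

[MPR] W. H. Meeks III, J. Pérez, A. Ros, *The embedded Calabi–Yau conjecture for finite genus*, arXiv:1806.03104.

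[MR1] W. H. Meeks III, H. Rosenberg, *The uniqueness of the helicoid*, Ann. of Math. 161 (2005), 727–758.

[MR2] W. H. Meeks III, H. Rosenberg, *The minimal lamination closure theorem*, Duke Math. J. 133 (2006).

[Ne] R. W. Neel, *A martingale approach to minimal surfaces*, arXiv:0805.0556.

[W] B. White, *Controlling area blow-up in minimal or bounded mean curvature varieties*, arXiv:1207.3448.

[Z] L. Zalcman, *A heuristic principle in complex function theory*, Amer. Math. Monthly 82 (1975).
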